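\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\dist{\operatorname{dist}}
\newcommand\calA{\mathcal{A}}
\newcommand\calG{\mathcal{G}}
\newcommand\calW{\mathcal{W}}
\newcommand\calX{\mathcal{X}}
\newcommand\sfk{\mathsf{k}}
\newcommand\sfh{\mathsf{h}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large How rough can a solution of $u_t+H(Du)=0$\\[2mm]
in the plane be, if all data are smooth?}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.85\textwidth}
{\bf Abstract.}
The viscosity solution of $u_t+H(Du)=0$ with a smooth initial datum has a
gradient of bounded variation if $H$ is convex, or if there is only one space
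variable. We show that for nonconvex $H$ no quantitative regularity beyond
Lipschitz continuity survives, already in two space dimensions. Given any
modulus of continuity $\omega$, we construct a smooth Hamiltonian, depending on
the gradient alone, and a smooth initial datum such that for a whole interval of
times the $L^1$ modulus of continuity of $Du$ is not $O(\omega)$, and the points
of nondifferentiability have infinite Hausdorff measure for the gauge
$r^2/\omega(r)$. The proof uses one curved shock to perform an infinite sequence
of prescribed operations on a function of one variable.
\end{minipage}
\end{center}

\section{Introduction}

The Cauchy problem for the Hamilton--Jacobi equation
\begin{equation}\label{eq:HJ}
 u_t+H(Du)=0\ \text{ in }(0,\infty)\times\R^n,\qquad u(0,\cdot)=u_0,
\end{equation}
has a unique Lipschitz viscosity solution whenever $H$ is continuous and $u_0$
is Lipschitz \cite{CL,BCD}. It describes value functions in optimal control and
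differential games, as well as fronts whose speed depends on their orientation.
Even for smooth $H$ and $u_0$ the gradient generally becomes discontinuous in
finite time, and one would like to know how much regularity is left afterwards.

For convex $H$ the answer is classical. If $u_0$ has bounded second derivatives
then $u(t,\cdot)$ is semiconcave. Hence $Du(t,\cdot)\in BV_{\rm loc}$, and the
set $\Sigma_t$ of points where $u(t,\cdot)$ is not differentiable is countably
$(n-1)$-rectifiable, see \cite{AAC,CS} and the survey \cite{CC}. If $H$ is
uniformly convex, then $Du(t,\cdot)\in SBV_{\rm loc}$ except for countably many
$t$ \cite{BDR}. Bounded variation also holds for arbitrary smooth $H$ in two
cases. One is that of convex or concave $u_0$, by Hopf's formula \cite{BE}. The
other is $n=1$, where $u_x$ is the entropy solution of a scalar conservation law
and its total variation does not increase \cite{Kr,KR}.

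Much less is known for nonconvex $H$ and $n\ge2$. The structure of the shocks
has been studied by Evans \cite{Ev1,Ev2} and, in a piecewise smooth setting, by
Melikyan \cite{Me}. A distinctive feature is that characteristics can leave a
shock tangentially. Roos \cite{Ro} showed that, for every Hamiltonian with
bounded second derivatives which is neither convex nor concave, some viscosity
solution cannot be recovered from the characteristics issuing from its initial
datum. Examples of irregular solutions are available in other settings.
Bianchini, Dutta and Nguyen \cite[Section 5]{BDN} gave a planar solution with
$Du(1,\cdot)\notin BV_{\rm loc}$ for a degenerate convex Hamiltonian, starting
from an initial datum which is only Lipschitz. Tran and Yu \cite{TY} constructed
a continuous function on $\R^4$ which solves $H(Du)=c$, with $H$ smooth, for a
whole interval of constants $c$. These results leave open whether the evolution
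\eqref{eq:HJ}, with smooth $H$ and $u_0$, keeps the gradient in $BV$ or at least
in some fractional Sobolev space.

We answer this question in the negative in the lowest possible dimension, $n=2$,
and hence for all $n\ge2$. In fact, translations of $Du(t,\cdot)$ can converge
in $L^1$ more slowly than any prescribed rate, and $\Sigma_t$ can have Hausdorff
dimension $n$, see Theorem~\ref{th:main}. We stress that the Hamiltonian does
not depend on $t$ or $x$, so that the fine structure cannot be imposed through
the coefficients.

The proof has three parts. In Section~\ref{sec:main} we produce a very irregular
Lipschitz function of one variable from a smooth one, by a sequence of
elementary operations whose sizes decay exponentially. The procedure corrects
its own errors, so that each operation needs to be performed only approximately.

In Section~\ref{sec:wall} we show that a problem with a state constraint on a
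moving boundary can be transformed into a problem of the form \eqref{eq:HJ} with
smooth data, in the same dimension. The boundary becomes a shock, and its motion
is encoded in $u_0$.

In Section~\ref{sec:operations} we choose the Hamiltonian and the motion of the
boundary so that the trace of the solution undergoes the required operations.
The main step is the duplication of a profile, which takes place when the
boundary touches twice a line along which two families of characteristics
travel. Section~\ref{sec:discussion} contains some comments on the scope of the
result.

We use the following standard facts \cite{CL,BCD}. If $K$ is Lipschitz and $V$
is bounded and Lipschitz, the equation $w_s+K(Dw)=V$ in the whole space, with a
Lipschitz initial datum, has a unique viscosity solution which is Lipschitz on
bounded time intervals. It solves the equation almost everywhere, the comparison
principle holds, and the speed of propagation is finite. Viscosity inequalities
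are stable under locally uniform and half-relaxed limits. The letter $c$ denotes
positive constants which may change from line to line.

\section{Smooth data give no more than Lipschitz regularity}\label{sec:main}

By a modulus we mean a continuous, concave, increasing function
$\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$.

\begin{theorem}\label{th:main}
Let $n\ge2$ and let $\omega$ be a modulus. There are $H,u_0\in C_c^\infty(\R^n)$
such that the viscosity solution of \eqref{eq:HJ} has the following properties
for every $t\in[1,2]$:
\begin{itemize}
\item[(i)] $\displaystyle\limsup_{h\downarrow0}\frac1{\omega(h)}
 \int_{\R^n}|Du(t,x+he_1)-Du(t,x)|\,dx=\infty$;
\item[(ii)] the set $\Sigma_t$ has infinite Hausdorff measure for the gauge
 $r^n/\omega(r)$.
\end{itemize}
In particular, if $\omega(r)=1/|\log r|$ for small $r$, then $Du(t,\cdot)$ is
neither in $BV_{\rm loc}$ nor in $W^{\sigma,1}_{\rm loc}$ for any $\sigma>0$,
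and $\Sigma_t$ has Hausdorff dimension $n$.
\end{theorem}

Let $\calX$ be the set of bounded $1$-Lipschitz functions $g:\R\to\R$.

\begin{definition}
A map $T:\calX\to\calX$ is an \emph{elementary operation of size $a>0$} if it is
of one of the following two types:
\begin{itemize}
\item[(I)] $Tg=B_ag:=\max\{g(\cdot-a),g(\cdot+a)\}$;
\item[(II)] $Tg=f(a,\cdot)$, where $f$ is the viscosity solution of
$f_s+G(f_y)=0$, $f(0,\cdot)=g$, for a given $1$-Lipschitz function $G$ with
$G(0)=0$.
\end{itemize}
\end{definition}

These maps preserve order and commute with the addition of constants, so they do
not increase uniform distances. Moreover $\|Tg-g\|_\infty\le a$. By the
Hopf--Lax formula, the choices $G(p)=|p|$ and $G(p)=-(|p|-\beta)_+$ give the
operations
\[
 E_ag(y):=\min_{|h|\le a}g(y+h),\qquad
 C_{a,\beta}\,g(y):=\max_{|h|\le a}\big(g(y+h)-\beta|h|\big),
\]
known in mathematical morphology as an erosion and a dilation. The next result
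says that a planar equation with smooth data can carry out any sufficiently
rapidly decaying sequence of elementary operations. Its proof occupies
Sections~\ref{sec:wall} and~\ref{sec:operations}.

\begin{theorem}\label{th:sim}
For $j\ge1$ let $T_j$ be an elementary operation of size $a_j$ and let
$\eps_j\in(0,1)$. Assume that
\begin{equation}\label{eq:decay}
 \lim_{j\to\infty}a_j\,(j/\eps_j)^N=0\qquad\text{for all }N\in\N,
\end{equation}
and let $v_1\in\calX\cap C^\infty(\R)$. Then there are functions $v_j\in\calX$
with
\begin{equation}\label{eq:sim}
 \|v_{j+1}-T_jv_j\|_\infty\le\eps_ja_j\qquad\text{for all }j\ge1,
\end{equation}
which converge uniformly to some $v\in\calX$, and there are
$H,u_0\in C_c^\infty(\R^2)$, with the following property. For every $t\in[1,2]$
there are a nondegenerate compact interval $J$ and a smooth function $\Phi$ on
$[\inf v,\sup v]\times J$, with $\partial_1\Phi>0$, such that the solution of
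\eqref{eq:HJ} obeys
\begin{equation}\label{eq:readout}
 u(t,y,z)=\Phi(v(y),z)\qquad\text{for }|y|\le2,\ z\in J.
\end{equation}
\end{theorem}

The error made in one step of \eqref{eq:sim} is eventually much larger than the
sizes of the later steps. We therefore need a combination of operations which
turns an approximate corner into exact ones. We say that $g$ has an
\emph{$(\alpha,\ell,\delta)$-tooth} at $y_0$ if, for some $b\in\R$,
\[
 \big|g(y)-b+\alpha\dist(y-y_0,2\ell\Z)\big|\le\delta\ell
 \qquad\text{for }|y-y_0|\le3\ell .
\]

\begin{lemma}\label{lem:round}
Let $\frac12\le\beta<\alpha\le1$, $0<\eta\le\frac1{16}$, $m\in\N$ with
$2^{-m}\le\eta/4$, and $\delta\le\min\{2^{-7}(\alpha-\beta),\eta/8\}$. Set
$\ell':=2^{-m}(1-\eta)\ell$ and
\[
 R:=B_{\ell'}\,B_{2\ell'}\cdots B_{2^{m-1}\ell'}\,E_{\ell/4}\,C_{\ell/2,\beta}\,.
\]
If $g\in\calX$ has an $(\alpha,\ell,\delta)$-tooth at $y_0$, then there are
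$b_*,y_*\in\R$ with $|y_*-y_0|\le\eta\ell/4$ such that
\begin{equation}\label{eq:round}
 Rg(y)=b_*-\beta\dist(y,Y)\qquad\text{for }|y-y_*|\le(1-\eta/2)\ell,
\end{equation}
where $Y:=\{y_*+i\ell':\ i\text{ odd},\ |i|<2^m\}$. In particular $Rg$ has a
$(\beta,\ell',0)$-tooth at every point of $Y$ other than the first and the last.
\end{lemma}

\begin{proof}
We can assume $y_0=b=0$ and $\ell=1$. Set $g_1:=C_{1/2,\beta}\,g$,
$g_2:=E_{1/4}\,g_1$, and $\sigma:=1/64$, so that $2\delta\le(\alpha-\beta)\sigma$.
If $|y|\le3/8$ and $\sigma<|y'|\le1$, then
\[
 g(y')-\beta|y-y'|\le\delta-(\alpha-\beta)|y'|-\beta|y|
 \le-\delta-\beta|y|\le g(0)-\beta|y|.
\]
Hence for $|y|\le3/8$ we have
$g_1(y)=\max_{|y'|\le\sigma}(g(y')-\beta|y-y'|)$, and this differs from
$-\beta|y|$ by at most $\delta$. In particular $g_1(y)=b_\pm-\beta|y|$ for
$\sigma\le\pm y\le3/8$, with $|b_\pm|\le\delta$. Since
$2\delta<\beta(1/8-\sigma)$, for $|y|\le1/8$ the minimum of $g_1$ over
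$[y-\frac14,y+\frac14]$ is attained at an endpoint. This gives
\begin{equation}\label{eq:corner}
 g_2(y)=b_*-\beta|y-y_*|\qquad\text{for }|y|\le1/8,
\end{equation}
with $y_*:=(b_+-b_-)/(2\beta)$ and $b_*:=(b_++b_-)/2-\beta/4$. Note that
$|y_*|\le2\delta\le\eta/4$.

Next, $g_1\le\delta-\beta\dist(\cdot,2\Z)$ on $[-\frac52,\frac52]$, and thus
$g_2\le\delta-\beta\min\{\dist(\cdot,2\Z)+\frac14,1\}$ on $[-2,2]$. It follows
that
\begin{equation}\label{eq:far}
 g_2(y)\le b_*+2\delta-\tfrac54\beta\eta\le b_*-\tfrac34\beta\eta
 \qquad\text{for }\tfrac18\le|y|\le2-\tfrac54\eta .
\end{equation}
The value $Rg(y)$ is the maximum of $g_2(y-i\ell')$ over all odd $i$ with
$|i|<2^m$. If $|y-y_*|\le1-\eta/2$, then $|y-i\ell'|\le2-\frac54\eta$ for all
these $i$, and $\dist(y,Y)\le\eta/2+\ell'\le\frac34\eta$. Therefore
\eqref{eq:round} follows from \eqref{eq:corner} and \eqref{eq:far}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
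Let $S$ be an infinite set of positive integers, to be chosen later. For $k\ge1$
we set $\eta_k:=2^{-4}$ if $k\in S$ and $\eta_k:=2^{-k-4}$ otherwise, and
\[
 \alpha_k:=\tfrac12+2^{-k},\quad \delta_k:=2^{-k-8},\quad m_k:=k+6,\quad
 \ell_{k+1}:=2^{-m_k}(1-\eta_k)\ell_k,
\]
with $\ell_1:=1$. Let $R_k$ be the map of Lemma~\ref{lem:round} with parameters
$\alpha_k,\eta_k,m_k,\delta_k,\ell_k$ and $\beta=\alpha_{k+1}$. It consists of
$k+8$ elementary operations, with sizes adding up to at most $2\ell_k$. Let
$T_1,T_2,\dots$ be the operations in $R_1,R_2,\dots$, in the order in which they
are applied, and let $\eps_j:=2^{-2k-17}$ if $T_j$ belongs to $R_k$. In this
case $j\le(k+8)^2$ and $a_j\le\ell_k\le2^{-k(k-1)/2}$, so that \eqref{eq:decay}
holds. We apply Theorem~\ref{th:sim}, taking for $v_1$ a mollification of
$-\dist(\cdot,2\Z)$ which has a $(1,1,\delta_1)$-tooth at $0$.

Let $g_k$ be the function $v_j$ to which the first operation of $R_k$ is
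applied. By \eqref{eq:sim},
\begin{equation}\label{eq:errors}
 \|g_{k+1}-R_kg_k\|_\infty\le2^{-2k-16}\ell_k\le\delta_{k+1}\ell_{k+1},
 \qquad \|v-R_kg_k\|_\infty\le6\ell_{k+1}.
\end{equation}
Starting from $Y_1:=\{0\}$, Lemma~\ref{lem:round} and \eqref{eq:errors} produce
finite sets $Y_k$ such that $g_k$ has an $(\alpha_k,\ell_k,\delta_k)$-tooth at
each point of $Y_k$. Every point of $Y_k$ generates $2^{m_k}-2$ points of
$Y_{k+1}$. Let $Z_k$ be the union of the intervals $[y-\ell_k,y+\ell_k]$,
$y\in Y_k$. These intervals have disjoint interiors, and each contains those
generated by it. Moreover
$|Z_{k+1}|=(1-\eta_k)(1-2^{1-m_k})|Z_k|$, so that
$|Z_{k+1}|\ge c\,(15/16)^{\#(S\cap[1,k])}$. We choose $S$ so sparse that
\begin{equation}\label{eq:sparse}
 \frac{|Z_{k+1}|}{\omega(\ell_k)}\ge\frac{|Z_{k+1}|}{\omega(2^{1-k})}
 \longrightarrow\infty .
\end{equation}

Let $k\in S$ and $y_0\in Y_k$. By \eqref{eq:round} and \eqref{eq:errors},
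\[
 \Big|v(y)-b_*+\alpha_{k+1}\big(|y-y_*|-\tfrac{15}{16}\ell_k\big)_+\Big|
 \le7\ell_{k+1}\qquad\text{for }|y-y_*|\le\tfrac{31}{32}\ell_k .
\]
Set $h_k:=\ell_k/64$. Since $\ell_{k+1}/\ell_k\to0$, for large $k\in S$ we obtain
\begin{equation}\label{eq:second}
 2v(y)-v(y+h_k)-v(y-h_k)\ge h_k/8
\end{equation}
whenever $|y-y_*-\frac{15}{16}\ell_k|\le h_k/2$. Thus \eqref{eq:second} holds on
a fraction $1/128$ of each interval of $Z_k$.

Consider first $n=2$, and fix $t\in[1,2]$. By \eqref{eq:readout}, a second
difference of $u$ in $y$ with step $h$ equals $\partial_1\Phi$ times that of
$v$, up to an error $O(h^2)$. Integrating \eqref{eq:second} we get, for large
$k\in S$,
\begin{align*}
 c\,h_k|Z_k|&\le\int_{\R^2}|2u(t,x)-u(t,x+h_ke_1)-u(t,x-h_ke_1)|\,dx\\
 &\le h_k\int_{\R^2}|Du(t,x+h_ke_1)-Du(t,x)|\,dx .
\end{align*}
Together with \eqref{eq:sparse} this proves (i).

If $v$ were differentiable at a point of $Z:=\bigcap_kZ_k$, the left-hand side
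of \eqref{eq:second} would be $o(h_k)$ on the interval of $Z_k$ containing that
point. Hence $Z\times J\subset\Sigma_t$. Let $\mu$ be the probability measure on
$Z$ which gives equal mass to all intervals of $Z_k$, for each $k$. If
$\ell_{k+1}\le r<\ell_k$, an interval of length $r$ meets at most
$3r/\ell_{k+1}$ intervals of $Z_{k+1}$, and so has mass at most $6r/|Z_{k+1}|$.
By \eqref{eq:sparse}, the product of $\mu$ with Lebesgue measure on $J$ gives
mass $o(r^2/\omega(r))$ to sets of diameter $r$, uniformly as $r\to0$. The mass
distribution principle yields (ii).

If $n>2$ we regard $u$ as independent of the additional variables, and multiply
$H$ by a cutoff function of $(p_3,\dots,p_n)$ which equals $1$ at the origin. By
finite speed of propagation, cutting off $u_0$ far away does not affect $u$ in a
given bounded set. The argument above then applies with $J$ replaced by
$J\times[0,1]^{n-2}$.
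\end{proof}

\section{Moving state constraints are shocks of a Cauchy problem}\label{sec:wall}

In this section we fix $v_1\in\calX\cap C^\infty(\R)$, a number $\Theta\ge1$,
and smooth functions $\gamma:\R\to\R$ and $K(p,q)=K_0(q)+P(p,q)$, with
$P\in C_c^\infty(\R^2)$, such that
\begin{equation}\label{eq:ass}
\begin{gathered}
 \gamma(r)=K_0(r)=r\ \text{ for }r\le0,\qquad 1\le\gamma'\le\Theta,\\
 K_0'(q)=\Theta+1\ \text{ for large }q,\qquad K(p,0)=0,\qquad K(p,q)\ge q .
\end{gathered}
\end{equation}
We consider the equation
\begin{equation}\label{eq:SC}
 w_s+K(w_y,w_z)=0\qquad\text{in }\Omega:=\{(s,y,z)\in\R^3:\ z\le\gamma(s)\}
\end{equation}
with the state constraint boundary condition \cite{So,CDL}. This means that a
\emph{subsolution} is a viscosity subsolution in the interior of $\Omega$,
whereas a \emph{supersolution} obeys $\phi_s+K(\phi_y,\phi_z)\ge0$ at every local
minimum point of $w-\phi$ relative to $\Omega$, including those on the boundary.
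A solution is a function with both properties.

\begin{theorem}\label{th:lift}
Problem \eqref{eq:SC} has a Lipschitz solution $w$ with $|w_y|\le1$ and
$w=v_1(y)$ for $s\le0$. For every sufficiently large $M$ there are
$F\in C_c^\infty(\R^2)$, a time $t_0<0$ and a smooth Lipschitz function $U_0$
such that the viscosity solution of $U_t=F(DU)$, $U(t_0,\cdot)=U_0$, obeys
\begin{equation}\label{eq:hodo}
 U\big(Ms-w(s,y,z),y,z\big)=s
\end{equation}
for all $(s,y,z)\in\Omega$ with $Ms-w(s,y,z)\ge0$.
\end{theorem}

Observe that $w$ is then bounded on bounded time intervals. We start with the
comparison principle. The argument is Soner's \cite{So}; we include it because
$K$ is not convex and the domain moves.

\begin{lemma}\label{lem:comp}
Let $w^-,w^+$ be Lipschitz on $\Omega\cap\{a\le s\le b\}$, and let them be a
subsolution and a supersolution of \eqref{eq:SC} for $a<s<b$, respectively. If
$w^-\le w^+$ for $s=a$, then $w^-\le w^+$ for $a\le s\le b$.
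\end{lemma}

\begin{proof}
Replacing $z$ by $z-\gamma(s)$, the domain becomes $\{z\le0\}$ and the
Hamiltonian becomes $K(p,q)-\gamma'(s)q$. We write $X=(s,y,z)$. The function
$w^--w^+$ is bounded above. If it is positive somewhere, then for a small fixed
$\nu>0$ and all small $\eta,\lambda>0$ the function
\[
 w^-(X)-w^+(X')-\frac1\lambda\big|X-X'+\sqrt\lambda\,e_3\big|^2
 -\eta\sqrt{1+|X'|^2}-\frac{\nu}{b-s'}
\]
has a maximum, which is bounded below by a positive constant. Comparing with the
choice $X=X'-\sqrt\lambda\,e_3$, we see that
$|X-X'+\sqrt\lambda\,e_3|\le c\lambda$ at a maximum point. For small $\lambda$
it follows that $s,s'\in(a,b)$, that $z<0$, and that the gradient of the
quadratic term is bounded. Subtracting the two viscosity inequalities gives
$\nu/(b-a)^2\le c(\eta+\lambda)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lift}]
\emph{Step 1. Existence of $w$.}
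Set $V:=\min\{(z-\gamma(s))_+,1\}$. For $m\in\N$ let $w^m$ solve
\[
 w^m_s+K(Dw^m)=mV\ \text{ in }(-1,\infty)\times\R^2,\qquad w^m(-1,y,z)=v_1(y).
\]
Since $K(p,0)=0$ we have $w^m\ge v_1$. The function $V$ is independent of $y$
and nondecreasing in the directions $(0,0,1)$ and $(1,0,\Theta)$. Comparing
$w^m$ with its translates we obtain, almost everywhere,
\[
 |w^m_y|\le1,\qquad w^m_z\ge0,\qquad w^m_s+\Theta w^m_z\ge0 .
\]
In $\Omega$ this gives $(\Theta+1)w^m_z-c\le K(Dw^m)=-w^m_s\le\Theta w^m_z$. Thus
the $w^m$ are equi-Lipschitz in $\Omega\cap\{s\ge-1\}$, and a subsequence
converges locally uniformly there to a subsolution $w$.

In the whole space we have $w^m_s+(\Theta+1)w^m_z\ge mV-c$, so that
$w^m\to\infty$ locally uniformly in $\{s>-1\}\setminus\Omega$. As $w^m_z\ge0$,
the lower half-relaxed limit of $w^m$ equals $w$ on $\Omega$ and $+\infty$
outside. Each $w^m$ is a supersolution of $w_s+K(Dw)=0$, and by stability $w$ is
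a supersolution of \eqref{eq:SC}.

For $s<0$ the function $v_1(y)$ also solves \eqref{eq:SC}. Indeed, a test
function at a boundary point has $\phi_s+\phi_z=0$, and $K(p,q)\ge q$. By
Lemma~\ref{lem:comp}, $w=v_1$ for $-1\le s\le0$, and we extend $w$ by $v_1$ to
$s<-1$.

\emph{Step 2. Definition of $F$.}
We extend $w$ to a $\Lambda$-Lipschitz function on $\R^3$, with $\Lambda\ge1$,
and write $x=(y,z)$ and $r:=1/(\Theta+1)$. The function
$K(\xi)-\xi\cdot DK(\xi)$ is bounded by \eqref{eq:ass}. Let $M>\Lambda$ be so
large that $\Lambda/(M-\Lambda)\le r/2$ and that
\[
 N(\lambda,\xi):=\lambda\big(M+K(\xi/\lambda)\big),\qquad \lambda>0,\ \xi\in\R^2,
\]
obeys $\partial_\lambda N\ge1$. As $\lambda\to0$ we have
$N\to\max\{\xi_2,(\Theta+1)\xi_2\}$. Hence for $|\xi|<r$ the equation
$N(\lambda,\xi)=1$ has a unique solution $\lambda=F_0(\xi)>0$, which is smooth
in $\xi$. We set $F:=\chi F_0$, where $\chi\in C_c^\infty(\{|\xi|<r\};[0,1])$
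equals $1$ for $|\xi|\le r/2$. In particular $F\ge0$.

\emph{Step 3. Exchanging time and the unknown.}
Define $W(t,x)$ by $MW-w(W,x)=t$. It is Lipschitz, with $|DW|\le r/2$ and
$W_t\ge1/(M+\Lambda)$. Let $\Psi:=\gamma^{-1}$, so that $\Psi'>r$, and set
\[
 \bar U(t,y,z):=\max\{W(t,y,z),\Psi(z)\}.
\]
This function is nondecreasing in $t$ and obeys \eqref{eq:hodo} on all of
$\Omega$. We claim that it is a viscosity solution of $\bar U_t=F(D\bar U)$.

Let $\phi\in C^1$ touch $\bar U$ from above or below at $(\bar t,\bar x)$, and
let $\bar s$ be their common value. At this point $\phi_t\ge0$. Suppose that
$\phi_t>0$ and $W\ge\Psi$ there. Then $(\bar s,\bar x)\in\Omega$, and the
relation $\phi(Ms-\psi(s,x),x)=s$ defines near $(\bar s,\bar x)$ a $C^1$ function
$\psi$ with $\psi(\bar s,\bar x)=w(\bar s,\bar x)$. By \eqref{eq:hodo}, $\psi$
touches $w$, relative to $\Omega$, from the same side as $\phi$ touches $\bar U$.
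Since $\psi_s=M-1/\phi_t$ and $D\psi=D\phi/\phi_t$,
\begin{equation}\label{eq:transfer}
 \phi_t\,\big(\psi_s+K(D\psi)\big)=N(\phi_t,D\phi)-1 .
\end{equation}

Assume that $\phi$ touches from above. If $W>\Psi$, then $\phi_t>0$,
$|D\phi|\le r/2$, and $(\bar s,\bar x)$ is an interior point of $\Omega$. Hence
\eqref{eq:transfer} gives $\phi_t\le F_0(D\phi)=F(D\phi)$. If $W\le\Psi$, then
$\phi$ also touches $\Psi$, and $\phi_t=0\le F(D\phi)$.

Assume now that $\phi$ touches from below. If $|D\phi|\ge r$ then
$F(D\phi)=0\le\phi_t$; this covers the case $W<\Psi$. If $W\ge\Psi$, $\phi_t>0$
and $|D\phi|<r$, then \eqref{eq:transfer} gives
$\phi_t\ge F_0(D\phi)\ge F(D\phi)$. It remains to consider $W\ge\Psi$ and
$\phi_t=0$. Then $W=\Psi$, because $W_t\ge1/(M+\Lambda)$. By \eqref{eq:hodo},
\[
 \phi\big(Ms-w(s,\bar y,\gamma(s)),\bar y,\gamma(s)\big)\le s
\]
near $\bar s$, with equality at $\bar s$. As $w$ is Lipschitz and $\phi_t=0$,
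the left-hand side has derivative $\phi_z\gamma'$ at $\bar s$. Hence
$\phi_z=1/\gamma'>r$, and again $F(D\phi)=0$. This proves the claim.

\emph{Step 4. A smooth initial datum.}
Set $W_0:=(t+v_1(y))/M$, which is a classical solution of $U_t=F(DU)$ since
$K(p,0)=0$. Let $t_1:=-\|v_1\|_\infty$ and $z_1:=2t_1/M$. For $t\le t_1$ we have
$\bar U=\max\{W_0,\Psi\}$. Indeed, $w=v_1$ for $s\le0$, and for $s>0$
\[
 Ms-w(s,y,\gamma(s))\ge\big(M-\Lambda(1+\Theta)\big)s-v_1(y)\ge t_1 .
\]
Choose $t_0<t_1$ with $W_0(t_0,\cdot)\le z_1-1$, and a smooth function
$\vartheta:\R\to[0,1]$ which vanishes for $z\le z_1-1$ and equals $1$ for
$z\ge z_1$. Then
\[
 U_0:=(1-\vartheta(z))\,W_0(t_0,y)+\vartheta(z)\,\Psi(z)
\]
is smooth and Lipschitz, and $W_0(t_0,\cdot)\le U_0\le\bar U(t_0,\cdot)$. Since
$F\ge0$, it is a time-independent subsolution. Therefore the solution $U$ with
$U(t_0,\cdot)=U_0$ obeys $\max\{W_0,U_0\}\le U\le\bar U$. The two bounds agree
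at time $t_1$, because $U_0=\Psi$ for $z\ge z_1$ and
$\Psi(z)=z\le W_0(t_1,\cdot)$ for $z\le z_1$. By uniqueness $U=\bar U$ for all
$t\ge t_1$, which gives \eqref{eq:hodo}.
\end{proof}

\section{Elementary operations on a moving boundary}\label{sec:operations}

The proof of Theorem~\ref{th:sim} rests on three general estimates for the
function $w$ of Theorem~\ref{th:lift}. The first one gives upper bounds.
Tangential inequalities of this type are familiar from Hamilton--Jacobi
equations with interfaces, see for example \cite{IM}.

\begin{lemma}\label{lem:trace}
Let $\zeta\in C^1((a,b)\times\R)$ with $\zeta(s,y)\le\gamma(s)$. Then
$f(s,y):=w(s,y,\zeta(s,y))$ obeys, in the viscosity sense,
\[
 f_s+\inf_{q\in\R}\big\{K(f_y-q\zeta_y,q)-q\zeta_s\big\}\le0 .
\]
\end{lemma}

\begin{proof}
Let $f-\phi$ have a strict local maximum at $(\bar s,\bar y)$. We maximize
\[
 w(s,y,z)-\phi(s,y)-\frac1\lambda\big(z-\zeta(s,y)+\sqrt\lambda\big)^2
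\]
over $(s,y)$ in a small closed disc around $(\bar s,\bar y)$ and $z\le\gamma(s)$.
Since $w$ is Lipschitz, at the maximum point
$q:=2(z-\zeta+\sqrt\lambda)/\lambda$ is bounded uniformly in $\lambda$. Hence
$(s,y)\to(\bar s,\bar y)$ as $\lambda\to0$, and $z<\gamma(s)$ for small
$\lambda$. The subsolution property gives
$\phi_s-q\zeta_s+K(\phi_y-q\zeta_y,q)\le0$, and we pass to the limit along a
subsequence.
\end{proof}

For lower bounds we say that a pair $(g,q)$, with $g$ Lipschitz and $q\in\R$,
\emph{supports $w$ at time $s$} if
\[
 w(s,y,z)\ge g(y)+q\,(z-\gamma(s))\qquad\text{for all }y\in\R,\ z\le\gamma(s).
\]
This property is preserved when $q$ is increased.

\begin{lemma}\label{lem:lower}
Let $(g,q_0)$ support $w$ at time $a$, and let $b>a$.
\begin{itemize}
\item[(i)] If $f$ is a Lipschitz subsolution of $f_s+P(f_y,q_0)=0$ with
$f(a,\cdot)=g$, then
$\big(f(b,\cdot)+\int_a^b(\gamma'q_0-K_0(q_0))\,ds,\ q_0\big)$ supports $w$ at
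time $b$.
\item[(ii)] If $q:[a,b]\to[q_0,\infty)$ is nondecreasing and
$P(\cdot,q(s))\le e$ for all $s$, then
$\big(g+\int_a^b(\gamma'q-K_0(q)-e)\,ds,\ q(b)\big)$ supports $w$ at time $b$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{lem:comp} to the subsolution
$f(s,y)+q_0(z-\gamma(a))-K_0(q_0)(s-a)$. For (ii), divide $[a,b]$ into short
intervals $[\sigma_i,\sigma_{i+1}]$, and use (i) on each of them with slope
$q(\sigma_i)$ and with $f_s=-e$. As $q$ is monotone, the resulting sums converge
to the integral when the partition is refined.
\end{proof}

The third estimate will show that at suitable times $w$ is supported by its own
trace. This allows us to restart the upper and the lower bound from the same
function, so that their gap does not accumulate.

\begin{lemma}\label{lem:slope}
Let $b,\bar q>0$, and assume that
$K(p,q)-K(p,\bar q)\ge\gamma'(s)(q-\bar q)$ for all $p\in\R$, $q\ge\bar q$ and
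$s\le b$. Then $(w(b,\cdot,\gamma(b)),\bar q)$ supports $w$ at time $b$.
\end{lemma}

\begin{proof}
The function $\tilde w(s,y,z):=\min_{h\ge0}\{w(s,y,z-h)+\bar qh\}$ is Lipschitz
and equals $w$ at $s=0$. We show that it is a supersolution for $0<s<b$.
Lemma~\ref{lem:comp} then gives $w\le\tilde w$, which implies the assertion.

Let $\phi$ touch $\tilde w$ from below at a point of $\Omega$, and let $h$ be a
minimizer at that point. If $h=0$, or if the point is interior, then a translate
of $\phi$ touches $w$ from below and we are done. Otherwise the function
\[
 (s,y,z,z')\mapsto w(s,y,z')+\bar q(z-z')-\phi(s,y,z),\qquad z\le\gamma(s),
\]
has a local minimum at a point with $z'<z=\gamma(s)$. Varying $z$ gives
$\phi_z\ge\bar q$. Setting $z=\gamma(s)$ and using that $w$ is a supersolution,
we obtain
\[
 0\le\phi_s+\gamma'(s)(\phi_z-\bar q)+K(\phi_y,\bar q)
 \le\phi_s+K(\phi_y,\phi_z).\qedhere
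\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sim}]
Condition \eqref{eq:decay} is unchanged if all $\eps_j$ are divided by a
constant. We may therefore assume $\eps_j<1/8$, and it suffices to prove
\eqref{eq:sim} with $c\,\eps_ja_j$ on the right-hand side. In Steps 1--4 the
constants $c$ are absolute.

\emph{Step 1. Construction of $K$ and $\gamma$.}
We fix two smooth, nonnegative, $1$-Lipschitz functions $\sfk$ on $[0,1]$ and
$\sfh$ on $[0,\infty)$ such that
\begin{itemize}
\item $\sfk'=-1$ near $0$, $\sfk'=1$ near $1$, $|\sfk'|<1$ on
$[\frac14,\frac34]$, and $\sfk$ vanishes exactly at $\frac13$ and $\frac23$,
where $\sfk''>0$;
\item $\sfh'=-1$ near $0$, $\sfh$ is convex on $[0,1]$, $\sfh(1)=0$, and
$\sfh=\frac14$ on $[2,\infty)$.
\end{itemize}
We also fix $\chi^-\in C_c^\infty(\frac14,\frac12)$ and
$\chi^+\in C_c^\infty(\frac12,\frac34)$ with $\chi^-(\frac13)=\chi^+(\frac23)=1$,
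and $\chi^0\in C_c^\infty(-2,2)$ with $\chi^0=1$ on $[-1,1]$. If $T_j$ is of
type (I) we set $G_j^\pm(p):=\pm p\,\chi^0(p)$. If it is of type (II), with
Hamiltonian $G_j$, we let $G_j^+=G_j^-$ be the product of $\chi^0$ with a
mollification of $G_j$ on the scale $\eps_j$. In the latter case
$|G_j^\pm-G_j|\le\eps_j$ on $[-1,1]$.

Let $s_j:=1-1/j$, $I_j:=[s_j,s_{j+1}]$, $d_j:=|I_j|$, and
\[
 \kappa_j:=\frac{A\,a_j}{\eps_j^3d_j^2},\qquad
 \theta_1:=1,\qquad\theta_{j+1}:=\theta_j+2\kappa_j ,
\]
where $A$ is a large absolute constant. By \eqref{eq:decay} the limit
$\theta_\infty$ of $\theta_j$ is finite; we also write $s_\infty:=1$. The
intervals $I_j$ are used both for the time $s$ and for the slope $q$. For
$r\in I_j$ we write $\hat r:=(r-s_j)/d_j$. With
$\sfh_j(\hat r):=\eps_j\,\sfh(\min\{\hat r,1-\hat r\}/\eps_j)$, we define on $I_j$
\begin{gather*}
 K_0'(r):=\theta_j+\kappa_j\big(1+\sfk'(\hat r)\big),\qquad
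 \gamma'(r):=\theta_j+\kappa_j\big(1+\sfh_j'(\hat r)\big),\\
 P(p,r):=\frac{a_j}{d_j}\Big(\chi^-(\hat r)\,G_j^-(p)+\chi^+(\hat r)\,G_j^+(p)\Big).
\end{gather*}
We set $K_0(r)=\gamma(r)=r$ for $r\le0$, and $P(\cdot,r)=0$ for $r\notin(0,1)$.
Near $s_j$ we have $K_0'=\gamma'=\theta_j$ and $P=0$. The derivatives of order
$m\ge0$ of $K_0''$, $\gamma''$ and $P$ on $I_j$ are bounded by
$c_m\kappa_j(\eps_jd_j)^{-m-1}$, which tends to zero by \eqref{eq:decay}.
Therefore $P\in C_c^\infty(\R^2)$, and $K_0,\gamma$ are smooth on $(-\infty,1]$.
We extend $K_0$ and $\gamma$ smoothly, so that both are convex on $[1,\infty)$,
\[
 K_0'=\gamma'\ \text{ on }[1,2],\qquad\gamma''>0\ \text{ on }(1,2],
\]
and so that $\gamma'=\Theta$ and $K_0'=\Theta+1$ near $+\infty$, for some
$\Theta$.

We claim that for $1\le j\le\infty$
\begin{equation}\label{eq:support}
 K(p,q)\ge K_0(s_j)+\theta_j(q-s_j)\quad\text{for all }p,q,
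 \text{ with equality if }q=s_j.
\end{equation}
This holds with $K_0$ in place of $K$, since $K_0'\le\theta_j$ to the left of
$s_j$ and $K_0'\ge\theta_j$ to the right. If $q\in I_i$ and $P(p,q)\ne0$, then
$\frac14<\hat q<\frac34$, and the inequality for $K_0$ holds with a margin of at
least
\[
 \kappa_id_i\min\Big\{\int_0^{1/4}(1+\sfk'),\ \int_{3/4}^1(1-\sfk')\Big\}.
\]
For large $A$ this exceeds $c\,a_i/d_i\ge|P(p,q)|$, which proves
\eqref{eq:support}. The case $j=1$ shows that \eqref{eq:ass} holds. Another
consequence of \eqref{eq:support} is that, for $\theta\in[\theta_j,\theta_{j+1}]$,
the expression $K(p,q)-\theta q$ does not increase if $q\notin I_j$ is replaced
by the nearest endpoint of $I_j$, where it is independent of $p$. Its
minimization in $q$ can thus be restricted to $I_j$, even if $p$ depends on $q$.
The same is true for $K_0(q)-\theta q$.

\emph{Step 2. Definition of $v_j$.}
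Let $w$ be given by Theorem~\ref{th:lift}. Set $s_j':=s_j+\eps_jd_j$ and
$s_j'':=s_{j+1}-\eps_jd_j$. The graph of $\gamma$ has the same tangent line at
$s_j'$ and at $s_j''$, with slope $\bar\theta_j:=\theta_j+\kappa_j$. Let $\Gamma$
be obtained from $\gamma$ by following this line on each $[s_j',s_j'']$. Then
$\Gamma$ is convex and $C^1$, and $\gamma-\Gamma=\kappa_jd_j\sfh_j(\hat s)\ge0$
on $[s_j',s_j'']$. We define
\begin{gather*}
 L(\theta):=\sup_q\{\theta q-K_0(q)\},\qquad
 \calA(s):=\int_0^sL(\Gamma')\,ds',\\
 f(s,y):=w(s,y,\Gamma(s))-\calA(s),\qquad v_j:=f(s_j,\cdot),\qquad v:=f(1,\cdot).
\end{gather*}
This agrees with the given $v_1$. We have $v_j\in\calX$, and $v_j\to v$ uniformly
since $f$ is Lipschitz. By \eqref{eq:support} and Lemma~\ref{lem:slope},
\begin{equation}\label{eq:restart}
 \big(f(s_j,\cdot)+\calA(s_j),\ s_j\big)\ \text{ supports $w$ at time }s_j,
 \qquad 1\le j\le\infty,
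\end{equation}
the case $j=1$ being obvious.

In the next two steps $j$ is fixed, and we omit it from
$a_j,d_j,\eps_j,\kappa_j,\bar\theta_j,s_j',s_j''$ and $G_j^\pm$. On $I_j$ we have
\begin{equation}\label{eq:wells}
 K_0(q)-\bar\theta q+L(\bar\theta)=\kappa d\,\sfk(\hat q),\qquad |P|\le c\,a/d .
\end{equation}
The first expression vanishes exactly at $q^-:=s_j+d/3$ and $q^+:=s_j+2d/3$, and
$P(p,q^\pm)=\frac ad\,G^\pm(p)$.

\emph{Step 3. The lower bound.}
For $s\in[s_j,s']$ let $q(s)$ be the smallest point of $I_j$ which maximizes
$\gamma'(s)q-K_0(q)$. Since $\gamma$ is convex on this interval, $q$ is
nondecreasing, and $q(s')=q^-$. By \eqref{eq:restart} and
Lemma~\ref{lem:lower}(ii), the pair $(v_j+\calA(s')-c\eps a,\,q^-)$ supports $w$
at time $s'$. The same then holds with $q^+$ in place of $q^-$.

Let $g^\pm$ solve $g^\pm_s+\frac adG^\pm(g^\pm_y)=0$ with $g^\pm(s',\cdot)=v_j$.
As $s''-s'=(1-2\eps)d$, for both types of operation we have
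\[
 \max\{g^-(s'',\cdot),g^+(s'',\cdot)\}\ge T_jv_j-3\eps a .
\]
We use Lemma~\ref{lem:lower}(i) on $[s',s'']$, once with $q^-$ and once with
$q^+$. The mean value of $\gamma'$ on this interval is $\bar\theta$, so in both
cases the integral equals $L(\bar\theta)(s''-s')=\calA(s'')-\calA(s')$.
Increasing $q^-$ to $q^+$ at time $s''$ and taking the maximum of the two bounds,
we find that $(T_jv_j+\calA(s'')-c\eps a,\,q^+)$ supports $w$ at time $s''$.
Finally we apply Lemma~\ref{lem:lower}(ii) on $[s'',s_{j+1}]$, now with the
largest maximizer in $I_j$. Evaluating at $z=\gamma(s_{j+1})$ gives
\[
 v_{j+1}\ge T_jv_j-c\eps a .
\]

\emph{Step 4. The upper bound.}
Lemma~\ref{lem:trace} with $\zeta=\Gamma$ shows that $f_s\le c\,a/d$ on $I_j$.
Setting $\sigma_0:=s_j+2\eps d$ and $\sigma_1:=s_{j+1}-2\eps d$, the bound
$v_{j+1}\le T_jv_j+c\eps a$ will therefore follow from
\begin{equation}\label{eq:goal}
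 f(\sigma_1,\cdot)\le T_j\big(f(\sigma_0,\cdot)\big)+c\eps a .
\end{equation}
We first show that only the slopes $q^\pm$ matter. Let
\[
 \calG(p,\mu,\nu):=L(\bar\theta)+
 \inf_q\big\{K(p-\mu q,q)-(\bar\theta+\nu)q\big\}.
\]
If $|\mu|\le6/d$, $|\nu|\le18a/(\eps d^2)$ and $A$ is large, then
\begin{equation}\label{eq:twowell}
 \calG(p,\mu,\nu)\ge
 \min_\pm\Big\{\frac adG^\pm(p-\mu q^\pm)-\nu q^\pm\Big\}-\frac{\eps a}d .
\end{equation}
Indeed, $|\nu|\le\kappa$, so that the infimum can be restricted to $I_j$. There
$q\mapsto P(p-\mu q,q)-\nu q$ has Lipschitz constant at most $c\,a/(\eps d^2)$,
whereas $\kappa d\,\sfk(\hat q)\ge\kappa\dist^2(q,\{q^-,q^+\})/(cd)$. By
\eqref{eq:wells}, keeping only the points $q^\pm$ causes an error of at most
$c\,a^2/(\eps^2d^3\kappa)=c\,\eps a/(Ad)$.

If $T_j$ is of type (II), we use Lemma~\ref{lem:trace} with $\zeta=\Gamma$ and
\eqref{eq:twowell} with $\mu=\nu=0$. Since $|f_y|\le1$, we obtain
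$f_s+\frac adG_j(f_y)\le2\eps a/d$ for $\sigma_0<s<\sigma_1$, and
\eqref{eq:goal} follows by comparison.

Now let $T_j=B_a$. In this case we restrict $w$ to a surface which depends on
$y$, using the room between $\Gamma$ and $\gamma$. Choose smooth
$g,\bar g\in\calX$ with
\[
 0\le g-f(\sigma_0,\cdot)\le\eps a,\qquad 5\eps a\le\bar g-B_ag\le6\eps a .
\]
Let $\tau(s):=a(s-\sigma_0)/d$, and let $\rho$ be smooth with $\rho=0$ for
$s\le\sigma_1-\eps d$, $\rho(\sigma_1)=1$, and $0\le\rho'\le2/(\eps d)$. On
$[\sigma_0,\sigma_1]\times\R$ we set
\[
 \varphi^\pm(s,y):=(1-\rho(s))\,g(y\mp\tau(s))+\rho(s)\,\bar g(y).
\]
Where $\rho'\ne0$ we have $|\tau-a|\le5\eps a$, and thus
$g(y\mp\tau)\le\bar g(y)$. It follows that
\begin{equation}\label{eq:transport}
 |\varphi^\pm_y|\le1,\qquad
 \varphi^\pm_s\pm\frac ad\,\varphi^\pm_y\ge-\frac{\rho a}d .
\end{equation}
We define $\delta$ and $\varphi$ by
\[
 \delta:=\frac{\varphi^--\varphi^+}{q^+-q^-},\qquad
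 \varphi:=\varphi^-+q^-\delta=\varphi^++q^+\delta .
\]
Explicitly, $\delta=\frac3d(1-\rho)(g(y+\tau)-g(y-\tau))$. Hence $\delta$
vanishes at $s=\sigma_0$ and at $s=\sigma_1$, and
\[
 |\delta|\le\frac{6a}d,\qquad|\delta_y|\le\frac6d,\qquad
 |\delta_s|\le\frac{18a}{\eps d^2}.
\]
On $[\sigma_0,\sigma_1]$ we have $\gamma-\Gamma=\kappa d\eps/4\ge6a/d$. We can
therefore apply Lemma~\ref{lem:trace} with $\zeta=\Gamma+\delta$. It shows that
$\tilde f:=w(s,y,\Gamma+\delta)-\calA(s)$ is a viscosity subsolution of
$\tilde f_s+\calG(\tilde f_y,\delta_y,\delta_s)=0$. On the other hand
$\varphi-q^\pm\delta=\varphi^\pm$, so that \eqref{eq:twowell} and
\eqref{eq:transport} give
\[
 \varphi_s+\calG(\varphi_y,\delta_y,\delta_s)\ge-(\rho+\eps)\,\frac ad .
\]
The difference $\tilde f-\varphi$ is bounded, and it is nonpositive at
$s=\sigma_0$. The function $\calG$ is Lipschitz in $p$, uniformly in $\mu$ and
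$\nu$. Using the smooth test function
\[
 \varphi+\frac ad\int_{\sigma_0}^s(\rho+\eps)\,ds'
 +\lambda^2\sqrt{1+y^2}+\frac{\lambda}{\sigma_1-s},
\]
which is a strict supersolution for small $\lambda>0$, and letting
$\lambda\to0$, we conclude that $\tilde f\le\varphi+2\eps a$. At $s=\sigma_1$
this reads $f(\sigma_1,\cdot)\le\bar g+2\eps a$. This proves \eqref{eq:goal},
and with it \eqref{eq:sim}.

\emph{Step 5. The profile $v$ leaves the boundary.}
For $\sigma\in[1,2]$ the function $q\mapsto K(p,q)-\gamma'(\sigma)q$ is minimal
at $q=\sigma$, by \eqref{eq:support} with $j=\infty$ and the convexity of $K_0$
on $[1,\infty)$. Its minimum is
$-L(\gamma'(\sigma))=K_0(\sigma)-\sigma\gamma'(\sigma)$. We claim that, for
$s\ge\sigma$,
\begin{equation}\label{eq:fan}
 w\big(s,y,\gamma(\sigma)+\gamma'(\sigma)(s-\sigma)\big)
 =v(y)+\calA(\sigma)+L(\gamma'(\sigma))(s-\sigma).
\end{equation}
The inequality ``$\le$'' is Lemma~\ref{lem:trace} for the curve $\zeta$ which
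follows $\gamma$ on $[1,\sigma]$ and its tangent line afterwards. The inequality
``$\ge$'' follows from \eqref{eq:restart} with $j=\infty$ and
Lemma~\ref{lem:lower}(ii), with $q(s)=\min\{s,\sigma\}$ and $e=0$.

Since $\gamma''>0$ on $(1,2]$, the map
$(s,\sigma)\mapsto(s,\gamma(\sigma)+\gamma'(\sigma)(s-\sigma))$ is a
diffeomorphism from $(2,\infty)\times(1,2)$ onto the region $\calW$ between two
diverging half-lines. By \eqref{eq:fan} there is $w_*\in C^\infty(\calW)$ such
that
\[
 w(s,y,z)=v(y)+w_*(s,z)\qquad\text{for }(s,z)\in\calW,\ y\in\R .
\]

\emph{Step 6. Conclusion.}
Let $M,F,t_0,U_0,U$ be as in Theorem~\ref{th:lift}, and set
$Q(s,z):=Ms-w_*(s,z)$. For large $M$ we have $Q_s\ge1$ in $\calW$. Moreover, both
$Q$ and the distance from $\partial\calW$ tend to infinity along the half-line
$\sigma=3/2$. Hence there is $t_2>\|v\|_\infty$ such that for every $t\ge t_2$
this half-line contains a point $(\bar s,\bar z)$ with $Q(\bar s,\bar z)=t$,
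whose distance from $\partial\calW$ exceeds $\|v\|_\infty+2$. For
$|r|\le\|v\|_\infty+1$ and $z$ in a small interval $J$ around $\bar z$, the
equation $Q(s,z)=t+r$ has a smooth solution $s=\Phi(r,z)$, with
$\partial_1\Phi>0$. By \eqref{eq:hodo},
\[
 U(t,y,z)=\Phi(v(y),z)\qquad\text{for }y\in\R,\ z\in J .
\]
We set $H:=-(t_2-t_0)F$. Then $U(t_0+(t_2-t_0)t,y,z)$ solves \eqref{eq:HJ} with
datum $U_0$, and obeys \eqref{eq:readout} for every $t\ge1$. For $t\in[1,2]$ the
intervals $J$ can be taken in a fixed bounded set. By finite speed of
propagation, \eqref{eq:readout} remains true if $U_0$ is replaced by a function
$u_0\in C_c^\infty(\R^2)$ which agrees with it on a sufficiently large disc.
\end{proof}

\section{Discussion}\label{sec:discussion}

Theorem~\ref{th:main} cannot be improved with respect to the dimension, since
for $n=1$ the total variation of $u_x$ does not increase. Its conclusions are
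also optimal. Every solution of \eqref{eq:HJ} with Lipschitz datum is Lipschitz,
so translations of $Du(t,\cdot)$ converge in $L^1_{\rm loc}$, and $\Sigma_t$ is
a Lebesgue null set by Rademacher's theorem. We have shown that neither
statement holds with a rate common to all smooth $H$ and $u_0$. Growth
conditions on $H$ do not help, because $H$ can be modified outside a large ball
without changing $u$. For instance, one may require $H(p)=|p|^2$ for large $|p|$.

Smoothness of the data is compatible with this roughness for a simple reason.
The $j$-th operation occupies only an interval of length about $j^{-2}$ in the
variables $s$ and $q$, and its amplitude is exponentially small. It is therefore
small in every $C^m$ norm. Yet it acts on all teeth of the profile at once, so
that the number of teeth grows exponentially with $j$.

The construction uses functions which are flat at a point, and the exact double
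tangencies of $\gamma$ at $s_j'$ and $s_j''$. It therefore gives no information
on real analytic data or on generic Hamiltonians. We also note that both $H$ and
$u_0$ depend on the modulus $\omega$.

\end{document}
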